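\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
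\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}
\newcommand{\Wass}{\mathsf W}
\newcommand{\dd}{\mathrm d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Stationary cascade for the 3D cubic wave equation]{Stationary energy cascade for the three-dimensional cubic wave equation with an undamped inertial range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct stationary direct cascades for the three-dimensional cubic wave equation. Six Brownian motions force the lowest Fourier modes, and the damping acts only above an arbitrary wave number $N$. In the antiperiodic sector of the torus, and in a channel with Dirichlet walls, there is a unique invariant measure and it is exponentially mixing. Its mean energy flux through every scale of the inertial range equals the injection rate. Its energy is at least $N^{2/5-}$, and in the channel the mean energy is $O(N^4)$.

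Without the cubic term this problem has no invariant measure. The main tool is a nonlinear observability inequality, which bounds the energy by the dissipation even when any finite number of nonconstant modes is undamped. It follows from a high-amplitude limit and an algebraic rigidity lemma. An explicit multiplier at the wall gives the polynomial upper bound.
\end{abstract}

\maketitle

\section{Introduction}

The theory of wave turbulence \cite{ZLF} describes a steady state with three ranges of scales. Energy enters at small wave numbers and leaves at large ones. In between lies an inertial range with neither forcing nor damping, which the energy crosses at a constant rate. A mathematical account of this picture has to show that such a steady state exists, that it is unique and attracting, and how its size depends on the length of the inertial range.

Liu and Lu \cite{LL} recently proved exponential mixing for the cubic wave equation on $\T^3$ with finite rank noise and a strictly positive damping $a(x)$. In their model every mode is damped, and the linear equation is already stable. With a true inertial range the situation is different. The forced modes of the linear equation are then undamped oscillators, whose mean energy grows linearly forever. Even the existence of a steady state becomes a statement about nonlinear energy transfer.

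We settle these questions for
\begin{equation}\label{eq:intro}
\dd u=v\,\dd t,\qquad \dd v=(\Delta u-u^3-\gamma\Pi_{>N}v)\,\dd t+B\,\dd W_t
\end{equation}
in two geometries, apart from the exact exponent of the energy. Here $\Pi_{>N}$ is the projection on wave numbers $|k|>N$. There is no restriction on $N$, on $\gamma>0$, or on the strength of the noise.

The first result, Theorem \ref{thm:mix}, gives a unique invariant measure, a weighted Wasserstein spectral gap and exponential mixing. It allows a general damping operator whose kernel is a finite dimensional space of trigonometric polynomials not containing the constants. For example, force \eqref{eq:intro} on $\T^3$ with $\cos x_i,\sin x_i$, $1\le i\le3$, and start from rest. The law of the solution then converges exponentially to a spatially homogeneous steady state.

Theorems \ref{thm:cascade} and \ref{thm:channel} describe the steady state. The mean flux through the inertial range is exactly the injection rate, and the energy diverges with $N$. In a channel the mean energy $\bar E_N$ obeys
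\[
N^{2/5-}\lesssim\bar E_N\lesssim N^4 ,
\]
and the kinetic energy spectrum has a power-law lower bound over a range of scales that grows with $N$. For comparison, the nonrigorous Kolmogorov--Zakharov spectrum $n_k\sim|k|^{-5/3}$ of this equation \cite{MT} predicts $\bar E_N\sim N^{7/3}$.

The central step is the pathwise inequality of Theorem \ref{thm:obs}. At amplitude $A\gg1$ and on the time scale $1/A$, the equation reduces to $\ddot U+U^3=0$ at each point. If little energy is dissipated, then the velocity is almost a trigonometric polynomial. The displacement may still contain a frozen, rapidly oscillating part, which enters the limit equation through three unknown coefficients. A divided difference in time eliminates them, and a comparison of degrees shows that the limit is at rest. This contradicts the virial identity. The argument gives no explicit constants. In the channel we obtain them from a multiplier which expresses that the pressure of the waves must be transmitted to the wall.

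We now place the results among earlier ones. Invariant measures under partial damping have been studied for finite dimensional equations with quadratic nonlinearities, notably by Bedrossian and Liss \cite{BL} and by Bedrossian, Blumenthal, Callis and Liss \cite{BBCL}. The idea of proving a time-averaged coercivity estimate by rescaling at high energy comes from \cite{BL}. Our rigidity lemma is in the spirit of the classification of two-dimensional Euler flows with finite Fourier support in \cite{EHS}. A steady state for a three-mode cascade model was constructed in \cite{HLNS}. For damped--driven Schr\"odinger equations, see \cite{Bed} for flux laws, \cite{HK} for transfer to high frequencies, and \cite{GH} for the kinetic description. Mixing under degenerate noise is proved for Navier--Stokes in \cite{HM,KNS} and for wave and Schr\"odinger equations in \cite{LL,LLS,CXZ}, always with a stable linear part. We know of no earlier construction of a steady state for a Hamiltonian PDE with an undamped inertial range of arbitrary length.

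Once observability is known, Section \ref{sec:gap} follows the stable--compact strategy of \cite{LL}. From that paper we take the use of a weak norm, the compensation of a compact defect by a Cameron--Martin shift, and the Brownian separation argument. Compensation by a dense range goes back to \cite{KNS} for bounded noise, and the last step is the weak Harris argument of \cite{HMS}. We give complete proofs, since the hypotheses of \cite{LL} do not hold here. Randomized constant shifts make the coupling shorter, and rigidity replaces controllability.

Two questions are left open. Our exponents for $\bar E_N$ do not match. We also do not treat the full torus with an undamped constant mode, where spatially constant solutions of any energy dissipate nothing and observability fails.

\section{Settings and main results}

Let $\T^3=(\R/2\pi\mathbb Z)^3$ have total mass one, and write $\norm\cdot$, $\ip\cdot\cdot$ and $\norm\cdot_p$ for the $L^2$ norm, the $L^2$ product and the $L^p$ norm. We work in one of three classes of real functions:
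\begin{itemize}
\item[(P)] all periodic functions;
\item[(A)] antiperiodic functions, $f(x+(\pi,\pi,\pi))=-f(x)$;
\item[(C)] functions odd in $x_1$. This is the Dirichlet problem in the channel $(0,\pi)\times\T^2$.
\end{itemize}
Each class is preserved by $\Delta$ and by triple products. From now on $L^2$ and $H^s$ are the spaces of the chosen class, and
\[
\cH=H^1\times L^2,\qquad \cW=L^2\times H^{-1}.
\]
We consider
\begin{equation}\label{eq:spde}
\dd u=v\,\dd t,\qquad \dd v=(\Delta u-u^3-Dv)\,\dd t+B\,\dd W_t ,
\end{equation}
where $B\,\dd W=\sum_{j=1}^mb_j\,\dd W^j$, the $b_j$ are smooth members of the class, and $W$ is a standard Brownian motion in $\R^m$. We denote the solution by $X_t=(u_t,v_t)$, time derivatives by dots, and the Markov semigroup on $\cH$ by $P_t$. The energy, dissipation and injection rate are
\[
E(u,v)=\tfrac12\norm{\nabla u}^2+\tfrac12\norm v^2+\tfrac14\norm u_4^4,\qquad
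\cD(u,v)=\ip{Dv}v,\qquad \varepsilon=\tfrac12\sum_j\norm{b_j}^2 .
\]
We have $\norm\sx_\cH^2\le C(1+E(\sx))$. The sets $\BB_R=\{E\le R\}$ are bounded and weakly closed in $\cH$, hence compact in $\cW$.

\subsection{Damping and saturation}

\begin{assumption}\label{ass:D}
The operator $D$ is self-adjoint on $L^2$ and bounded on every $H^s$. Its kernel is a finite dimensional space of trigonometric polynomials that does not contain the function $1$. If $\Pi_0$ is the orthogonal projection on $\ker D$, then $\ip{Dv}v\ge\gamma_0\norm{v-\Pi_0v}^2$ for some $\gamma_0>0$.
\end{assumption}

In classes (A) and (C) this holds for $D=\gamma\Pi_{>N}$. In class (P) it holds for every bounded radial multiplier that is bounded below outside finitely many nonzero frequencies and vanishes on those. It also holds for the damping $a(x)$ of \cite{LL}.

\begin{definition}
The forcing is \emph{saturating} if the products of an odd number of the $b_j$ span a dense subspace of $L^2$.
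\end{definition}

This is the $L^2$ version of the condition in \cite{LL}. The following families are saturating, with arbitrary nonzero amplitudes:
\begin{align}
\text{(A):}\quad&\cos x_i,\ \sin x_i\quad(1\le i\le3),\label{eq:exA}\\
\text{(C):}\quad&\sin x_1\cdot\{1,\ \cos x_1,\ \cos x_2,\ \sin x_2,\ \cos x_3,\ \sin x_3\}.\label{eq:exC}
\end{align}
Indeed, odd products of the $e^{\pm\mathrm ix_j}$ give all $e^{\mathrm ik\cdot x}$ with $k_1+k_2+k_3$ odd. Adding the profile $1$ to \eqref{eq:exA} gives an example in class (P). For \eqref{eq:exC}, the products $b_jb_k$ separate the points of the open channel and have no common zero there. By Stone--Weierstrass they generate a dense subalgebra of $C_0((0,\pi)\times\T^2)$, and multiplying it by $\sin x_1$ gives a dense subspace of $L^2$.

\subsection{Main results}

For a cost $\delta$, let $\Wass_\delta(\mu_1,\mu_2)$ be the infimum of $\int\delta$ over all couplings of $\mu_1$ and $\mu_2$. Put $d_\cH(\sx,\sy)=1\wedge\norm{\sx-\sy}_\cH$. For positive parameters $\lambda,\alpha,r,\beta$, set $\cV=e^{\lambda E}$ and
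\begin{equation}\label{eq:costs}
\Gamma(\sx,\sy)=\norm{\sx-\sy}_\cW^\alpha\cV(\sx)\cV(\sy),\quad
d_0=1\wedge r^{-\alpha}\Gamma,\quad
d=\sqrt{d_0\,(1+\beta\cV(\sx)+\beta\cV(\sy))}.
\end{equation}

\begin{theorem}\label{thm:mix}
In any of the three classes, let $D$ satisfy Assumption \ref{ass:D} and let the forcing be saturating. There are $\lambda,\alpha,r,\beta,\tau>0$ and $\theta<1$ such that
\begin{equation}\label{eq:gap}
\Wass_d(\mu_1P_\tau,\mu_2P_\tau)\le\theta\,\Wass_d(\mu_1,\mu_2)
\end{equation}
for all probability measures $\mu_1,\mu_2$ on $\cH$. Equation \eqref{eq:spde} has exactly one invariant probability measure $\mu$. It satisfies $\int e^{\lambda E}\dd\mu<\infty$, and for some $C,\varrho>0$,
\begin{equation}\label{eq:mix}
\Wass_{d_\cH}(P_t(\sx,\cdot),\mu)\le Ce^{-\varrho t}e^{\lambda E(\sx)},\qquad \sx\in\cH,\ t\ge0 .
\end{equation}
\end{theorem}

We turn to \eqref{eq:intro} in class (A) or (C). Fix $\gamma>0$ and a saturating forcing with frequencies $|k|\le k_f$. One can take $k_f=1$ in \eqref{eq:exA} and $k_f=2$ in \eqref{eq:exC}. For $N\ge k_f$, let $\mu_N$ be the invariant measure for $D=\gamma\Pi_{>N}$, and let $\bar E_N=\int E\,\dd\mu_N$. If the amplitudes in \eqref{eq:exA} are equal, then uniqueness makes $\mu_N$ invariant under spatial translations. The rate at which the nonlinearity feeds the modes above $K$ is
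\[
F_K(u,v)=-\ip{u^3}{\Pi_{>K}v}.
\]

\begin{theorem}\label{thm:cascade}
In classes \textup{(A)} and \textup{(C)},
\begin{equation}\label{eq:flux}
\int F_K\,\dd\mu_N=\int\cD\,\dd\mu_N=\varepsilon,\qquad k_f\le K\le N .
\end{equation}
For every $0<\vartheta<2/5$ there are $C,c>0$, independent of $N$, such that
\begin{equation}\label{eq:lower}
\mu_N\{E\le N^\vartheta\}\le CN^{-c}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:channel}
In class \textup{(C)} there is an absolute constant $C$ such that
\begin{equation}\label{eq:upper}
\bar E_N\le C\Bigl(N^4+\frac{N\varepsilon}\gamma+\gamma\varepsilon\Bigr).
\end{equation}
Moreover, for every $0<\vartheta<1/10$ and all sufficiently large $N$,
\begin{equation}\label{eq:spectrum}
\int\norm{\Pi_{>K}v}^2\,\dd\mu_N\ge\frac{\bar E_N}{CK},\qquad 1\le K\le N^\vartheta .
\end{equation}
\end{theorem}

The bound \eqref{eq:spectrum} comes from the layer near the wall. It is not a prediction for the spectrum in the bulk.

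\section{A nonlinear observability inequality}

In this section only Assumption \ref{ass:D} is used. Because the noise is additive, \eqref{eq:spde} can be solved for every continuous path $\omega$ in place of $W$; see Lemma \ref{lem:path}. We write $\osc_J\omega=\sup_{s,t\in J}|\omega(t)-\omega(s)|$.

\begin{theorem}[Observability]\label{thm:obs}
There is $C_*\ge1$ such that, for every path $\omega$, every corresponding solution and every interval $J$ of length one,
\begin{equation}\label{eq:obs}
\int_JE(X_t)\,\dd t\le C_*\Bigl(1+(\osc_J\omega)^2+\int_J\cD(X_t)\,\dd t\Bigr).
\end{equation}
\end{theorem}

\subsection{Algebraic rigidity}

One lemma will exclude undamped motions both at finite energy and in the limit of infinite energy.

\begin{lemma}\label{lem:rigid}
Let $Z\in C^2([0,1];\ker D)$ with $Z(0)=0$, and let $\nu\in\{0,1\}$. Suppose there are measurable functions $c_0,c_1,c_2$ of $x$ alone such that, for every $s$,
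\begin{equation}\label{eq:rigid}
\ddot Z-\nu\Delta Z+Z^3+c_2Z^2+c_1Z+c_0=0\quad\text{a.e. on }\T^3 .
\end{equation}
Then $Z\equiv0$.
\end{lemma}

\begin{proof}
Suppose not. Since $1\notin\ker D$, some $Z(s)$ depends on one of the space variables, say $x_1$. Write $x=(x_1,x')$ and view $Z(s)$ as a Laurent polynomial in $\zeta=e^{\mathrm ix_1}$. Let $n$ be its largest degree over all $s$. As $Z$ is real, $n\ge1$.

The coefficient $\ell(s,x')$ of $\zeta^n$ is continuous, vanishes at $s=0$, and is not identically zero. Hence there are times $s_0,\dots,s_3$ and a nonempty open set of $x'$ on which the four numbers $\ell(s_i,x')$ are distinct. By Fubini, fix $x'$ in this set so that \eqref{eq:rigid} holds at all four times for almost every $x_1$.

Put $Z_i=Z(s_i,\cdot,x')$ and $Y_i=(\ddot Z-\nu\Delta Z)(s_i,\cdot,x')$. Each $Y_i$ has degree at most $n$, and $Z_i-Z_j$ has degree exactly $n$ for $i\ne j$. The third divided difference of a monic cubic polynomial equals one. Taking it at the nodes $Z_0,\dots,Z_3$ in \eqref{eq:rigid} gives
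\[
1+\sum_{i=0}^3\frac{Y_i}{\prod_{j\ne i}(Z_i-Z_j)}=0
\]
for almost every $\zeta$ on the unit circle. This is then an identity of rational functions. As $\zeta\to\infty$ the sum is $O(|\zeta|^{-2n})$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:small}
For all $R,\rho>0$ there is $\eta>0$ with the following property. If $\sx\in\BB_R$ and the solution from $\sx$ with $\omega=0$ satisfies $\int_0^1\cD(X_t)\,\dd t\le\eta$, then $\norm\sx_\cW\le\rho$.
\end{corollary}

\begin{proof}
Otherwise there are $\sx_n\in\BB_R$ with $\sx_n\to\sx\ne0$ in $\cW$ whose dissipation integrals tend to zero. By Lemma \ref{lem:path} their velocities converge weakly in $L^2(0,1;L^2)$ to the velocity $v$ of the solution from $\sx$. By lower semicontinuity, $v_t\in\ker D$ for all $t$.

Put $g=u_0$ and $Z=u-g$. Then $Z\in C^2([0,1];\ker D)$ and $\ddot Z-\Delta Z+(Z+g)^3-\Delta g=0$. At $t=0$ this shows $\Delta g\in L^2$, so Lemma \ref{lem:rigid} gives $Z=0$. Thus $-\Delta g+g^3=0$, and pairing with $g$ gives $g=0$. Hence $\sx=0$, a contradiction.
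\end{proof}

\subsection{Observability at high energy}

\begin{proposition}\label{prop:window}
There is $\eta\in(0,1/2]$ with the following property. Suppose $E(X_{t_0})=A^4$ with $A\ge1/\eta$. If $I\ni t_0$ is an interval of length $1/A$ and $\osc_I\omega\le\eta A^2$, then
\[
\int_I\cD(X_t)\,\dd t\ge\eta\int_IE(X_t)\,\dd t .
\]
\end{proposition}

\begin{proof}
Suppose there are counterexamples with $\eta_n\to0$ and amplitudes $A_n\to\infty$. We may assume $I_n=[0,1/A_n]$ and $\omega_n(0)=0$. For $0\le s\le1$ set
\[
U_n(s)=A_n^{-1}u_n(s/A_n),\qquad V_n=\dot U_n,\qquad \bar V_n(s)=V_n(s)-A_n^{-2}B\omega_n(s/A_n).
\]
Then $V_n-\bar V_n\to0$ in $C([0,1];L^2)$, and
\begin{equation}\label{eq:rescaled}
\partial_s\bar V_n=A_n^{-2}\Delta U_n-U_n^3-A_n^{-1}DV_n .
\end{equation}
By \eqref{eq:ybound}, the fourth root of the energy changes by $O(1+\eta_nA_n)=o(A_n)$ on $I_n$. Therefore
\begin{equation}\label{eq:unit}
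\tfrac12\norm{V_n}^2+\tfrac12A_n^{-2}\norm{\nabla U_n}^2+\tfrac14\norm{U_n}_4^4\to1\quad\text{uniformly in }s .
\end{equation}

\emph{Step 1. Compactness of the velocity.}
The failure of the conclusion gives $(1-\Pi_0)V_n\to0$ in $L^2(0,1;L^2)$. By \eqref{eq:rescaled} and \eqref{eq:unit}, $\Pi_0\bar V_n$ is bounded in $C^1([0,1];\ker D)$. Along a subsequence there is thus $Z\in C^1([0,1];\ker D)$, with $Z(0)=0$, such that
\[
V_n\to\dot Z\ \text{ in }L^2(0,1;L^2),\qquad U_n-g_n\to Z\ \text{ in }C([0,1];L^2),\qquad g_n:=U_n(0).
\]

\emph{Step 2. The limit equation.}
Both $U_n$ and $g_n$ are bounded in $L^4$, so the second convergence also holds in $C([0,1];L^3)$. Hence $U_n^3-(g_n+Z)^3\to0$ in $C([0,1];L^1)$. Along a further subsequence, $g_n^j\rightharpoonup m_j$ in $L^{4/j}(\T^3)$ for $j=1,2,3$. Passing to the limit in \eqref{eq:rescaled} in the sense of distributions, we get
\[
\ddot Z+Z^3+3m_1Z^2+3m_2Z+m_3=0 .
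\]
All terms but the first are continuous in $s$ with values in $L^{4/3}$. So $Z$ is $C^2$ and the equation holds for every $s$. Lemma \ref{lem:rigid} gives $Z=0$, that is, $V_n\to0$ in $L^2(0,1;L^2)$.

\emph{Step 3. The virial identity.}
By \eqref{eq:rescaled},
\[
A_n^{-2}\norm{\nabla U_n}^2+\norm{U_n}_4^4=\ip{\bar V_n}{V_n}-A_n^{-1}\ip{DV_n}{U_n}-\partial_s\ip{\bar V_n}{U_n}.
\]
Multiply by $s(1-s)$, and integrate the last term by parts. The integral of the right side tends to zero by Step 2. So the weighted integral of every term in \eqref{eq:unit} tends to zero, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Let $\Lambda=\eta^{-4}+\eta^{-2}(\osc_J\omega)^2$. Proposition \ref{prop:window} applies at every $t_0\in J$ with $E(X_{t_0})\ge\Lambda$, and its intervals have length at most $1/2$. In the first half of $J$, take the first such time and the interval starting there. Then take the first such time at or after the end of that interval, and so on. As $E$ is bounded on $J$, finitely many nonoverlapping subintervals of $J$ cover the part of the first half where $E\ge\Lambda$. Treat the second half in the same way, moving backward from the right endpoint. This gives $\int_JE\le\Lambda+2\eta^{-1}\int_J\cD$.
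\end{proof}

\subsection{Lyapunov structure}

\begin{proposition}\label{prop:lyap}
There are $c_0\in(0,1)$ and $\lambda_0,C_0>0$ such that, for $0<\lambda\le\lambda_0$, $\sx\in\cH$ and integers $n\ge1$,
\begin{align}
\EE\,e^{\lambda E(X_n)}&\le\exp\{\lambda(1-c_0)^nE(\sx)+\lambda C_0/c_0\},\label{eq:lyapa}\\
\EE\exp\Bigl\{\lambda E(X_n)+\lambda c_0\int_0^nE(X_t)\,\dd t\Bigr\}&\le\exp\{\lambda(1-c_0)E(\sx)+\lambda C_0n\}.\label{eq:lyapb}
\end{align}
\end{proposition}

\begin{proof}
Put $c_0=1/(8C_*)$, $p(t)=\lambda(1-c_0+c_0t)$ and $O=\osc_{[0,1]}W$. All integrals below are over $[0,1]$. The energy identity \eqref{eq:ito} gives
\[
\lambda E(X_1)-\lambda(1-c_0)E(\sx)=\lambda c_0\int E-\int p\,\cD+\varepsilon\int p+\int p\,\dd\cM .
\]
Since $p\ge\lambda/2$, \eqref{eq:obs} gives $\int p\,\cD\ge4\lambda c_0\int E-\frac\lambda2(1+O^2)$. If $2\varepsilon\lambda\le c_0$, then also $\int p^2\dd\langle\cM\rangle\le2\lambda c_0\int E$. Hence
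\[
\lambda E(X_1)+\lambda c_0\int E\le\lambda(1-c_0)E(\sx)+\lambda(1+\varepsilon)+\frac\lambda2O^2+\int p\,\dd\cM-\int p^2\dd\langle\cM\rangle .
\]
Exponentiate and use Cauchy--Schwarz. The stochastic exponential of $2\int p\,\dd\cM$ has mean at most one. For small $\lambda$ we have $\EE e^{\lambda O^2}\le e^{C\lambda}$, by Gaussian integrability and Jensen's inequality. This proves \eqref{eq:lyapb} for $n=1$. Both estimates follow by iteration with the Markov property; for \eqref{eq:lyapa} one uses the successive exponents $\lambda(1-c_0)^j$.
\end{proof}

\section{Spectral gap of the wave equation}\label{sec:gap}

Let $\mathsf C_T$ be the space of continuous paths $[0,T]\to\R^m$ starting at zero, with the supremum norm and Wiener measure $\mathbf P$. Let $H_T$ be the Cameron--Martin space. The value at time $T$ of the solution with data $(\sx,\omega)$ is denoted by $\Phi(\sx,\omega)$.

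\subsection{Stable--compact structure}

Let $S(t)$ be the semigroup generated by
\[
\mathbb A(u,v)=(v,\ \Delta u-u-(D+\Pi_0)v).
\]
The operator $D+\Pi_0$ is bounded and bounded below by a positive constant. Differentiating $\norm{(u,v)}_\cH^2+\kappa\ip uv$ with $\kappa$ small shows that $S(t)$ decays exponentially on $\cH$. The isomorphism $\mathbb A:\cH\to\cW$ commutes with $S(t)$, so
\begin{equation}\label{eq:S}
\norm{S(t)}_{\mathcal L(\cH)}+\norm{S(t)}_{\mathcal L(\cW)}\le C_Se^{-\varpi t}
\end{equation}
for some $\varpi>0$. The artificial damping $\Pi_0$ has finite rank and will go into the compact defect.

Let $\cU\in L^1(0,T;L^3(\T^3))$ be a potential that preserves the class. For $\xi\in\cW$ and $h\in H_T$, consider
\begin{equation}\label{eq:lin}
\ddot z-\Delta z+D\dot z+\cU z=B\dot h,\qquad Z_0=\xi,
\end{equation}
where $Z=(z,\dot z)$. Its mild form is
\begin{equation}\label{eq:mild}
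Z_t=S(t)\xi+\int_0^tS(t-s)\bigl(0,(1-\cU)z+\Pi_0\dot z+B\dot h\bigr)\,\dd s .
\end{equation}
By \eqref{eq:potential} and Gronwall's inequality it is well posed in $\cW$, and we write $Z_T=\cJ[\cU]\xi+\cA[\cU]h$.

If $u$ and $\tilde u$ correspond to $(\sx,\omega)$ and $(\sy,\omega')$, set $\cU(\sx,\sy,\omega,\omega')=u^2+u\tilde u+\tilde u^2$. When $\omega'=\omega+h$, the difference $\tilde u-u$ solves \eqref{eq:lin} with this potential. Thus
\begin{equation}\label{eq:secant}
\Phi(\sy,\omega+h)-\Phi(\sx,\omega)=\cJ[\cU](\sy-\sx)+\cA[\cU]h .
\end{equation}
In particular, two solutions $X,Y$ driven by the same path satisfy
\begin{equation}\label{eq:diff}
\sup_{t\le T}\norm{X_t-Y_t}_\cW\le C\exp\Bigl\{L\int_0^T\bigl(1+E(X_t)+E(Y_t)\bigr)\dd t\Bigr\}\norm{\sx-\sy}_\cW ,
\end{equation}
with $C$ and $L$ independent of $T$.

\begin{lemma}\label{lem:sc}
The operators $\cJ[\cU]\in\mathcal L(\cW)$ and $\cA[\cU]\in\mathcal L(H_T,\cW)$ are norm continuous functions of $\cU\in L^1L^3$, and $\cJ[\cU]-S(T)$ is compact. If $\BB_R$ has the topology of $\cW$, then $\cU:\BB_R^2\times\mathsf C_T^2\to L^1L^3$ is continuous.
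\end{lemma}

\begin{proof}
Norm continuity follows from \eqref{eq:mild}, \eqref{eq:potential} and Gronwall's inequality. If $\cU$ is bounded, \eqref{eq:mild} shows that $\cJ[\cU]-S(T)$ maps $\cW$ boundedly into $\cH$, so it is compact on $\cW$. Bounded potentials are dense, which gives compactness in general.

Finally, along a convergent sequence in $\BB_R\times\mathsf C_T$ the displacements converge in $C([0,T];L^2)$ by Lemma \ref{lem:path}. They are bounded in $L^2L^{12}$ by Lemma \ref{lem:str}. By interpolation they converge in $L^2L^6$, so their products converge in $L^1L^3$.
\end{proof}

\subsection{Dense range of the Malliavin derivative}

Let $c^{1/2}$ be the space of functions on $[0,T]$ whose modulus of continuity at scale $h$ is $o(h^{1/2})$. Let $\Omega_*\subset\mathsf C_T$ be the set of full measure from Lemma \ref{lem:sep}.

\begin{proposition}\label{prop:dense}
Assume saturation. If $\sx\in\cH$, $\omega\in\Omega_*$ and $u$ is the corresponding solution, then $\cA[3u^2]$ has dense range in $\cW$.
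\end{proposition}

\begin{proof}
\emph{Step 1. The adjoint equation.}
Every functional on $\cW$ has the form $(z,\dot z)\mapsto\ip{q_T}{\dot z}-\ip{\dot q_T-Dq_T}z$ with $(q_T,\dot q_T)\in\cH$. Let $(q,\dot q)\in C([0,T];\cH)$ solve
\[
\ddot q=\Delta q+D\dot q-3u^2q
\]
with these terminal data. Along \eqref{eq:lin} with $\xi=0$, the derivative of $\ip q{\dot z}-\ip{\dot q-Dq}z$ is $\ip q{B\dot h}$. So if the functional annihilates the range, then $\ip q{b_j}\equiv0$ for every $j$. We shall prove that, for every smooth $\phi$ in the class,
\begin{equation}\label{eq:prop}
\ip q\phi\equiv0\quad\Longrightarrow\quad\ip q{\phi b_jb_k}\equiv0\quad(1\le j,k\le m).
\end{equation}
Saturation then gives $q\equiv0$, so the functional is zero.

\emph{Step 2. Time regularity.}
Put $\bar v=v-B\omega$. Then $u,q\in CH^1\cap C^1L^2$ and $\bar v,\dot q\in CL^2\cap C^1H^{-1}$. By interpolation, increments over a time $h$ are uniformly $o(h^{1/2})$, in $L^3$ for $u,q$ and in $H^{-1/2}$ for $\bar v,\dot q$. We also have $\norm{fg}_{H^{1/2}}\le C\norm f_{H^1}\norm g_{H^1}$, because $W^{1,3/2}\subset H^{1/2}$. Combining these facts with H\"older's inequality in $L^3\times L^6\times L^2$, we find that
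\[
\ip{\dot q}{u^2\phi}\in c^{1/2},\qquad\ip q{u\bar v\phi}\in c^{1/2}.
\]
For smooth $\psi$, the function $\ip q{u^2\psi}$ is $C^1$, so the adjoint equation shows that $\ip{\dot q}\psi$ is $C^2$.

\emph{Step 3. Separation.}
Differentiating $\ip q\phi=0$ twice gives $3\ip q{u^2\phi}=\ip q{\Delta\phi}+\ip{\dot q}{D\phi}$. The right side is $C^2$. Differentiating the left side, we obtain
\[
\ip{\dot q}{u^2\phi}+2\ip q{u\bar v\phi}+2\sum_j\ip q{u\phi b_j}\,\omega^j\in C^1 .
\]
The coefficients of the $\omega^j$ are $C^1$. By Step 2 and Lemma \ref{lem:sep}, $\ip q{u\phi b_j}\equiv0$. One more derivative gives
\[
\ip{\dot q}{u\phi b_j}+\ip q{\bar v\phi b_j}+\sum_k\ip q{\phi b_jb_k}\,\omega^k=0 .
\]
Every pairing here is $C^1$, and Lemma \ref{lem:sep} yields \eqref{eq:prop}.
\end{proof}

\subsection{Coupling at low energy}

\begin{proposition}\label{prop:couple}
Assume saturation. Fix $T,R,\delta>0$ and put $\rho=C_Se^{-\varpi T}$. There are $r_1,C_3>0$ with the following property. For $\sx,\sy\in\BB_R$ with $\norm{\sx-\sy}_\cW\le r_1$, there are two Brownian paths $\omega,\omega'$ on one probability space, and a partition of that space into events $G_1,G_2,G_3$, such that
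\begin{enumerate}
\item on $G_1$, $\norm{\Phi(\sy,\omega')-\Phi(\sx,\omega)}_\cW\le2\rho\norm{\sx-\sy}_\cW$;
\item on $G_2$, $\omega'=\omega$, and $\PP(G_2)\le\delta$;
\item $\PP(G_3)\le C_3\norm{\sx-\sy}_\cW$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\BB_R$ is compact in $\cW$, it suffices to treat $\sx,\sy$ in a small $\cW$-neighborhood of a fixed $\sz\in\BB_R$.

\emph{Step 1. Finitely many compensators.}
Let $\bar\omega\in\Omega_*$, and let $u$ be the solution with data $(\sz,\bar\omega)$. Approximate the compact operator $\cJ[3u^2]-S(T)$ by one of finite rank. Then approximate a basis of the range of the latter using Proposition \ref{prop:dense}. This gives $L_{\bar\omega}\in\mathcal L(\cW,H_T)$ such that
\begin{equation}\label{eq:comp}
\norm{\cJ[\cU]-\cA[\cU]L_{\bar\omega}}_{\mathcal L(\cW)}<2\rho
\end{equation}
for $\cU=3u^2$. By Lemma \ref{lem:sc} there is $s_{\bar\omega}>0$ such that \eqref{eq:comp} holds for $\cU=\cU(\sx,\sy,\omega,\omega')$ whenever $\sx,\sy\in\BB_R$ are within $s_{\bar\omega}$ of $\sz$ and $\omega,\omega'$ are within $3s_{\bar\omega}$ of $\bar\omega$.

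As $\mathsf C_T$ is separable, finitely many of the balls $B(\bar\omega,s_{\bar\omega})$ cover a set of measure at least $1-\delta$. Denote their centers, radii and operators by $\omega_i,s_i,L_i$, $1\le i\le n$. Put
\[
\psi_i=1\wedge(2-\norm{\cdot-\omega_i}_\infty/s_i)_+,\qquad
\varphi_i=\psi_i\prod_{j<i}(1-\psi_j),\qquad\varphi_0=\prod_{j\le n}(1-\psi_j).
\]
These Lipschitz functions satisfy $\sum_{i=0}^n\varphi_i=1$ and $\int\varphi_0\,\dd\mathbf P\le\delta$.

\emph{Step 2. A randomized shift.}
Let $h_0=0$ and $h_i=-L_i(\sy-\sx)$ for $i\ge1$. Take $\sx,\sy$ so close to $\sz$ that they are within $s_i$ of it and $\norm{h_i}_\infty\le s_i$ for all $i\ge1$. Sample $\omega$ from $\mathbf P$, then choose $\iota=i$ with probability $\varphi_i(\omega)$, and put $\tilde\omega=\omega+h_\iota$. On $\{\iota\ge1\}$, \eqref{eq:secant} and \eqref{eq:comp} give
\[
\norm{\Phi(\sy,\tilde\omega)-\Phi(\sx,\omega)}_\cW\le2\rho\norm{\sx-\sy}_\cW .
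\]

\emph{Step 3. Correction of the marginal.}
Let $\mathbf P_h$ be the translate of $\mathbf P$ by $h$. The law of $\tilde\omega$ is $\sum_i\varphi_i(\cdot-h_i)\mathbf P_{h_i}$, whereas $\mathbf P=\sum_i\varphi_i\mathbf P$. The Cameron--Martin formula and Pinsker's inequality give $\norm{\mathbf P_h-\mathbf P}_{\rm var}\le\norm h_{H_T}$. Hence the two laws differ in variation by at most
\[
\sum_i\bigl(\operatorname{Lip}(\varphi_i)\norm{h_i}_\infty+\norm{h_i}_{H_T}\bigr)\le C_3\norm{\sx-\sy}_\cW .
\]
By maximal coupling and gluing, there is $\omega'$ of law $\mathbf P$ with $\PP(\omega'\ne\tilde\omega)\le C_3\norm{\sx-\sy}_\cW$. Take $G_3=\{\omega'\ne\tilde\omega\}$, $G_2=\{\iota=0\}\setminus G_3$, and let $G_1$ be the rest.
\end{proof}

\subsection{Proof of the mixing theorem}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
We abbreviate $\Wass_\delta(P_t(\sx,\cdot),P_t(\sy,\cdot))$ by $\Wass_\delta^t(\sx,\sy)$. All costs are continuous on $\cH^2$. By convexity of the optimal cost \cite[Theorem 4.8]{Vil}, bounds on $\Wass_\delta^t(\sx,\sy)$ can therefore be integrated against any coupling of initial laws.

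Fix $\lambda=\lambda_0/4$ and $\alpha=\min\{1/2,\lambda c_0/L\}$. Combine \eqref{eq:diff}, Cauchy--Schwarz, and \eqref{eq:lyapb} with exponent $4\lambda$. For solutions driven by the same noise and integers $n\ge1$, this gives
\begin{equation}\label{eq:sync}
\Bigl\lVert\sup_{t\le n}\norm{X_t-Y_t}_\cW^\alpha\,\cV(X_n)\cV(Y_n)\Bigr\rVert_{L^2(\PP)}
\le e^{C_1n}\bigl(\cV(\sx)\cV(\sy)\bigr)^{-c_0}\,\Gamma(\sx,\sy).
\end{equation}
By \eqref{eq:lyapa} and Young's inequality there are $C_2,K_0\ge1$ such that
\begin{equation}\label{eq:foster}
P_n\cV^2\le C_2\cV^2,\qquad P_n\cV\le\tfrac18\cV+K_0,\qquad n\ge1 .
\end{equation}

\emph{Step 1. Contraction of $d_0$.}
Choose, in this order, an integer $T\ge1$, a level $R$ and $\delta>0$ such that
\[
C_2(2C_Se^{-\varpi T})^\alpha\le\tfrac18,\qquad e^{C_1T-\lambda c_0R}\le\tfrac12,\qquad e^{C_1T}\sqrt\delta\le\tfrac18 .
\]
With $r_1,C_3$ from Proposition \ref{prop:couple}, let $r=\min\{r_1,1/(4C_3)\}$. We claim that
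\begin{equation}\label{eq:contract}
\Wass_{d_0}^T(\sx,\sy)\le\tfrac12d_0(\sx,\sy)\qquad\text{if }d_0(\sx,\sy)<1 .
\end{equation}
If one of the points is outside $\BB_R$, this follows from \eqref{eq:sync}. Otherwise note that $\norm{\sx-\sy}_\cW\le r\,d_0(\sx,\sy)$, and use the coupling of Proposition \ref{prop:couple}. By Cauchy--Schwarz, $G_1$ contributes at most $d_0/8$ because of \eqref{eq:foster}, and $G_2$ contributes at most $d_0/8$ because of \eqref{eq:sync}. The event $G_3$ contributes at most $C_3rd_0\le d_0/4$. This proves \eqref{eq:contract}. Since $d_0\le1$, it also follows that $P_T$ never increases $\Wass_{d_0}$.

\emph{Step 2. Energy sublevels are small.}
Define $R'$ by $e^{\lambda R'}=8K_0$, and choose $\rho'>0$ with $(4\rho')^\alpha e^{2\lambda(R'+1)}\le r^\alpha/2$. Let $\eta$ be given by Corollary \ref{cor:small} for $(R',\rho')$, and fix an integer $n>2R'/\eta$.

For $\sx,\sy\in\BB_{R'}$, the two solutions with $\omega=0$ stay in $\BB_{R'}$ and together dissipate at most $2R'$. So for some $0\le j<n$, both dissipate at most $\eta$ during $[jT,jT+1]$. At time $jT$ both then have $\cW$-norm at most $\rho'$.

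By Lemma \ref{lem:path}, if $\sup_{[0,nT]}|W|$ is below a threshold independent of $\sx,\sy$, the stochastic solutions at time $jT$ lie in $\BB_{R'+1}$ and have $\cW$-norm at most $2\rho'$. Their $d_0$-distance is then at most $1/2$. Let $2\kappa>0$ be the probability of this event for $W$, and put $\tau=nT$. Since $P_T$ is nonexpanding,
\begin{equation}\label{eq:smallset}
\Wass_{d_0}^\tau(\sx,\sy)\le\Wass_{d_0}^{jT}(\sx,\sy)\le1-\kappa,\qquad\sx,\sy\in\BB_{R'} .
\end{equation}

\emph{Step 3. The spectral gap.}
Put $\beta=\kappa/(4K_0)$ and $s=\cV(\sx)+\cV(\sy)$. By Cauchy--Schwarz and \eqref{eq:foster},
\[
\Wass_d^\tau(\sx,\sy)^2\le\Wass_{d_0}^\tau(\sx,\sy)\,(1+\beta s/8+2\beta K_0).
\]
We bound the ratio of the right side to $d(\sx,\sy)^2$. If $d_0<1$, it is at most $5/8$ by \eqref{eq:contract}. If $d_0=1$ and $s\le8K_0$, it is at most $(1-\kappa)(1+\kappa/2)$ by \eqref{eq:smallset}. If $d_0=1$ and $s>8K_0$, it is at most $(1+3\beta K_0)/(1+8\beta K_0)$. This proves \eqref{eq:gap}.

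\emph{Step 4. The energy topology.}
Let $Z=Y-X$ be the difference of two solutions driven by the same noise. We have $\norm{\cU z}\le\norm\cU_6\norm z_3$ and $\norm z_3\le C\norm z^{1/2}\norm z_{H^1}^{1/2}$. So \eqref{eq:mild} gives
\[
\norm{Z_t}_\cH\le C_Se^{-\varpi t}\norm{\sx-\sy}_\cH+\Theta_t\sup_{s\le t}\norm{Z_s}_\cW^{1/2},
\]
where
\[
\Theta_t=C\int_0^te^{-\varpi(t-s)}\bigl(1+\norm{u_s}_{12}^2+\norm{\tilde u_s}_{12}^2\bigr)\norm{Z_s}_\cH^{1/2}\,\dd s .
\]
Apply Lemma \ref{lem:str} with $\sigma=1/2$ on each interval $[j,j+1]$, followed by \eqref{eq:moments} and \eqref{eq:foster}. This yields $\EE\Theta_t\le C(\cV(\sx)+\cV(\sy))$ uniformly in $t$. Next use $1\wedge(a+b)\le a+b^\alpha$, Cauchy--Schwarz, $2\alpha\le1$ and \eqref{eq:sync}. When $d_0(\sx,\sy)<1$ we get
\[
\Wass_{d_\cH}^t(\sx,\sy)\le Ce^{-\varpi t}(\cV(\sx)+\cV(\sy))+Ce^{C_1t}d(\sx,\sy).
\]
When $d_0=1$ this bound is trivial. Together with \eqref{eq:gap} and \eqref{eq:foster} it gives
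\[
\Wass_{d_\cH}^{k\tau+t}(\sx,\sy)\le C\bigl(e^{-\varpi t}+e^{C_1t}\theta^k\bigr)(\cV(\sx)+\cV(\sy)).
\]
Taking $t$ to be a small fixed fraction of the total time, up to an error $\tau$, we obtain $\varrho>0$ such that
\begin{equation}\label{eq:twopoint}
\Wass_{d_\cH}^t(\sx,\sy)\le Ce^{-\varrho t}(\cV(\sx)+\cV(\sy)),\qquad t\ge0 .
\end{equation}

By \eqref{eq:twopoint} and \eqref{eq:foster}, the sequence $P_n(\sx,\cdot)$ is Cauchy for the complete metric $\Wass_{d_\cH}$. Its limit $\mu$ does not depend on $\sx$. It is $P_1$-invariant by the Feller property, and $\int\cV\,\dd\mu<\infty$ by \eqref{eq:foster}. Since $P_nf\to\int f\,\dd\mu$ pointwise for bounded continuous $f$, it is the only $P_1$-invariant probability measure. Hence $\mu P_s=\mu$ for all $s\ge0$. Integrating \eqref{eq:twopoint} in $\sy$ against $\mu$ gives \eqref{eq:mix}.
\end{proof}

\section{Flux and energy of the cascade}

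From now on $D=\gamma\Pi_{>N}$, the class is (A) or (C), and constants do not depend on $N$. Fix a smooth radial function $0\le\chi\le1$, equal to one on $|\xi|\le1$ and to zero on $|\xi|\ge2$. Let $Q_K$ be the Fourier multiplier with symbol $\chi(k/K)$. It is bounded on every $L^p$, uniformly in $K$.

\subsection{Constant flux and accumulation of energy}

The next estimate says that a solution of moderate energy dissipates very little for a long time.

\begin{lemma}\label{lem:slow}
Let $0<\sigma<1$, $1\le R\le T$ with $T$ an integer, and $\sx\in\BB_R$. Then
\[
\EE\int_0^T\cD(X_t)\,\dd t\le C_\sigma\bigl(R+N^{-2\sigma}T^{4+2\sigma}\bigr).
\]
\end{lemma}

\begin{proof}
Let $Q=Q_{N/6}$. Since $\Pi_{>N}(Qu)^3=0$,
\[
\Pi_{>N}u^3=\Pi_{>N}\bigl[(u^2+u\,Qu+(Qu)^2)(1-Q)u\bigr].
\]
Put $r=6/(1-\sigma)$. The space $H^{1-\sigma}$ embeds in $L^p$ with $1/p=1/2-2/r$, so
\[
\norm{\Pi_{>N}u^3}\le C\norm u_r^2\norm{(1-Q)u}_{H^{1-\sigma}}\le CN^{-\sigma}\norm u_r^2\norm u_{H^1}.
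\]
By Lemma \ref{lem:str} and \eqref{eq:moments}, the quantities $G_j=\int_j^{j+1}\norm{\Pi_{>N}u^3}\,\dd t$ satisfy $\EE G_j^2\le CN^{-2\sigma}T^{3+2\sigma}$ for $0\le j<T$.

The function $z=\Pi_{>N}u$ solves $\ddot z-\Delta z+\gamma\dot z=-\Pi_{>N}u^3$, with no noise. On nonzero frequencies the associated semigroup decays exponentially, with constants depending only on $\gamma$. Duhamel's formula and Young's convolution inequality give $\int_0^T\norm{\dot z}^2\dd t\le C(\norm\sx_\cH^2+\sum_{j<T}G_j^2)$. Take expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
By Theorem \ref{thm:mix}, the stationary solution has energy moments of all orders. Taking expectations in \eqref{eq:ito} gives $\int\cD\,\dd\mu_N=\varepsilon$. For $k_f\le K\le N$ the noise has no component above $K$, so
\[
\frac{\dd}{\dd t}\,\frac12\bigl(\norm{\nabla\Pi_{>K}u}^2+\norm{\Pi_{>K}v}^2\bigr)=F_K-\cD .
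\]
Stationarity now gives \eqref{eq:flux}.

For \eqref{eq:lower}, take $R,T,\sx$ as in Lemma \ref{lem:slow}, and let $f(e)=\int_0^e(1+s/R)^{-1/4}\dd s$. Then $0<f'\le1$ and $e|f''(e)|\le f'(e)/4$. By \eqref{eq:ito} and It\^o's formula,
\[
\frac\varepsilon2\,\EE\int_0^Tf'(E(X_t))\,\dd t\le\EE f(E(X_T))+\EE\int_0^T\cD(X_t)\,\dd t .
\]
We have $f'\ge1/2$ on $[0,R]$. Also $\EE f(E(X_T))\le CR^{1/4}T^{3/4}$, by Jensen's inequality and $\EE E(X_T)\le R+\varepsilon T$. Lemma \ref{lem:slow} therefore gives
\[
\sup_{\sx\in\BB_R}\frac1T\int_0^TP_t(\sx,\BB_R)\,\dd t\le C\bigl((R/T)^{1/4}+N^{-2\sigma}T^{3+2\sigma}\bigr)=:\delta .
\]
For the stationary solution, Jensen's inequality and the Markov property give
\[
\mu_N(\BB_R)^2\le\EE\Bigl(\frac1T\int_0^T\mathbf 1_{\BB_R}(X_t)\,\dd t\Bigr)^2\le2\delta\,\mu_N(\BB_R).
\]
Thus $\mu_N(\BB_R)\le2\delta$. Given $\vartheta<2/5$, choose $\sigma<1$ and $\vartheta'$ with $\vartheta<\vartheta'<2\sigma/(3+2\sigma)$. Taking $R=N^\vartheta$ and $T=\lceil N^{\vartheta'}\rceil$ proves \eqref{eq:lower}.
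\end{proof}

\subsection{A multiplier at the wall}

We now work in class (C), and all constants in this subsection are absolute. For a linear operator $M$, the derivative of $\ip v{Mu}$ along the undamped, unforced equation is
\[
\cR_M(u,v)=\ip v{Mv}+\ip{\Delta u-u^3}{Mu}.
\]
We compute with smooth functions. For every $M$ used below, the formulas show that $\cR_M$ extends continuously to $\cH$.

\begin{proposition}\label{prop:mult}
For every $K\ge1$ there is an operator $M$ such that $\norm{Mu}\le C\norm{\nabla u}$ and
\begin{equation}\label{eq:mult}
\cR_M(u,v)\le-E(u,v)+C\bigl(K\norm{\Pi_{>K}v}^2+K^4\bigr).
\end{equation}
\end{proposition}

\begin{proof}
For $0<\ell\le1$ and $|x_1|\le\pi$, let
\[
w_\ell(x_1)=\frac{\ell\sqrt{1+\ell^2}}{\ell^2+\sin^2(x_1/2)}\asymp\frac\ell{\ell^2+x_1^2}.
\]
This weight is even, has mean one, and satisfies $|w_\ell''|\le3\ell^{-2}w_\ell$. Let $a_\ell$ be the odd primitive of $1-w_\ell$. It is periodic and $|a_\ell|\le\pi$. Define the Morawetz-type operator
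\[
M_\ell=a_\ell\,\partial_1+\tfrac12a_\ell' .
\]
Since $w_\ell\le C/|x_1|$ and $u$ vanishes at $x_1=0$, Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\norm{w_\ell u}+\norm{M_\ell u}\le C\norm{\partial_1u}.
\end{equation}
Put $\cP=\int(|\partial_1u|^2+\frac14u^4)$. Integration by parts gives
\begin{align}
\cR_{M_\ell}&=-\cP+\int w_\ell\bigl(|\partial_1u|^2+\tfrac14u^4\bigr)-\tfrac14\int w_\ell''u^2,\label{eq:R1}\\
\cR_{w_\ell}&=\int w_\ell\bigl(v^2-|\nabla u|^2-u^4\bigr)+\tfrac12\int w_\ell''u^2.\label{eq:R2}
\end{align}
We use two widths, $1/K$ and $\delta\le1/K$, and write $w=w_{1/K}$ and $Q=Q_K$.

\emph{Step 1. The thin layer carries kinetic energy.}
Add \eqref{eq:R1} and \eqref{eq:R2} with $\ell=\delta$, and use $\frac14|w_\delta''|u^2\le w_\delta(\frac34u^4+C\delta^{-4})$. Then split $v=Qv+(1-Q)v$, using $w_\delta\le C/\delta$. This gives
\begin{equation}\label{eq:step1}
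\cR_{M_\delta+w_\delta}\le-\cP+2\int w_\delta|Qv|^2+C\delta^{-1}\norm{\Pi_{>K}v}^2+C\delta^{-4}.
\end{equation}

\emph{Step 2. The thick layer carries a limited potential energy.}
From \eqref{eq:R1} with $\ell=1/K$ and $\frac14|w''|u^2\le w(\frac18u^4+CK^4)$,
\begin{equation}\label{eq:step2}
\cR_{-M_{1/K}}\le\cP-\tfrac18\int wu^4+CK^4 .
\end{equation}

\emph{Step 3. Low frequencies are small in the thin layer.}
Let $\tilde Qf(x)=\int_{\R^3}K^3(1+K|y|)^{-6}|f(x-y)|\,\dd y$. Both $Q$ and $K^{-2}\Delta Q$ are convolutions on $\R^3$ with a Schwartz kernel at scale $1/K$. If $Q'$ is either one, then $|Q'f|+K^{-1}|\partial_1Q'f|\le C\tilde Qf$. The function $\tilde Qf$ changes by at most a constant factor over distances $1/K$. If $f$ is odd in $x_1$, then $Q'f$ vanishes at $x_1=0$, and hence
\[
|Q'f(x)|\le C\min\{1,K|x_1|\}\,\tilde Qf(x),\qquad|x_1|\le\pi .
\]
Next, $w_\delta\min\{1,K|x_1|\}^2\le C\delta K\,w$. Also $w(x_1+y_1)\le C(1+K|y_1|)^2w(x_1)$, so Minkowski's inequality shows that $\tilde Q$ is bounded on $L^p(w\,\dd x)$ for $p\ge1$. By H\"older's inequality in these spaces,
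\[
\int w_\delta|Qu|\,|Q(\Delta u-u^3)|\le C\delta K\int w\,(K^2u^2+u^4).
\]
Consequently
\begin{equation}\label{eq:step3}
\cR_{-Qw_\delta Q}\le-\int w_\delta|Qv|^2+C'\delta K\Bigl(\int wu^4+K^4\Bigr).
\end{equation}

\emph{Step 4. Combination.}
We may assume $C'\ge1$. Take $\delta=1/(32C'K)$ and
\[
M'=M_\delta+w_\delta-\tfrac12M_{1/K}-2Qw_\delta Q .
\]
By \eqref{eq:step1}--\eqref{eq:step3} and $\cP\ge\frac14\norm u_4^4$,
\[
\cR_{M'}\le-\tfrac18\norm u_4^4+C\bigl(K\norm{\Pi_{>K}v}^2+K^4\bigr).
\]
The rest of the energy is controlled by
\begin{align*}
\cR_{\frac12-Q}&=-\tfrac12\norm v^2+\ip v{(1-Q)v}-\tfrac12\norm{\nabla u}^2+\ip{\nabla u}{Q\nabla u}-\ip{u^3}{(\tfrac12-Q)u}\\
&\le-E+\norm{\Pi_{>K}v}^2+C''\bigl(\norm u_4^4+K^4\bigr),
\end{align*}
where we used $\ip{\nabla u}{Q\nabla u}\le4K^2\norm u^2$. So $M=\frac12-Q+8C''M'$ satisfies \eqref{eq:mult}. Its norm bound follows from \eqref{eq:hardy}.
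\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channel}]
Take $M$ from Proposition \ref{prop:mult}. Apply It\^o's formula to Fourier truncations of the solution and pass to the limit, using that $\cR_M$ is continuous on $\cH$ and that $u^3\in L^2$. This gives
\[
\dd\ip v{Mu}=\bigl(\cR_M-\ip{Dv}{Mu}\bigr)\dd t+\ip{Mu}{B\,\dd W}.
\]
Hence $\int\cR_M\,\dd\mu_N=\int\ip{Dv}{Mu}\,\dd\mu_N$. Since $\norm{Dv}^2=\gamma\cD$, we have $|\ip{Dv}{Mu}|\le\frac12E+C\gamma\cD$. By \eqref{eq:mult} and \eqref{eq:flux},
\begin{equation}\label{eq:allK}
\bar E_N\le C\Bigl(K\int\norm{\Pi_{>K}v}^2\,\dd\mu_N+K^4+\gamma\varepsilon\Bigr),\qquad K\ge1 .
\end{equation}
For $K=N$ the integral equals $\varepsilon/\gamma$, which gives \eqref{eq:upper}. If $K\le N^\vartheta$ with $\vartheta<1/10$, then \eqref{eq:lower} shows that $K^4+\gamma\varepsilon=o(\bar E_N)$ as $N\to\infty$, uniformly in $K$. Absorbing these terms in \eqref{eq:allK} gives \eqref{eq:spectrum}.
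\end{proof}

\begin{remark}
The wall is essential in Proposition \ref{prop:mult}. Let $U\ne0$ solve $U''+U^3=0$ with least period $2\pi$. For $c>1$, the travelling wave $\sqrt{c^2-1}\,U(x_1-ct)$ solves the conservative equation in class (A). Its energy tends to infinity with $c$, while the fraction of its kinetic energy above $K$ is independent of $c$ and decays faster than any power of $K$. Averaging over a period shows that \eqref{eq:mult} cannot hold in class (A).
\end{remark}

\appendix

\section{Estimates for the stochastic wave equation}

Sobolev embedding and duality give
\begin{equation}\label{eq:potential}
\norm{\cU z}\le C\norm\cU_3\norm z_{H^1},\qquad\norm{\cU z}_{H^{-1}}\le C\norm\cU_3\norm z .
\end{equation}
For a path $\omega\in\mathsf C_T$, put $\bar v=v-B\omega$ and read \eqref{eq:spde} as
\[
\dot u=\bar v+B\omega,\qquad\partial_t\bar v=\Delta u-u^3-D(\bar v+B\omega).
\]

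\begin{lemma}\label{lem:path}
For $\sx\in\cH$ and $\omega\in\mathsf C_T$ there is a unique solution $X\in C([0,T];\cH)$. The function $y=(1+E(u,\bar v))^{1/4}$ satisfies
\begin{equation}\label{eq:ybound}
|\dot y|\le C(y+|\omega|).
\end{equation}
On bounded subsets of $\cH\times\mathsf C_T$ the solution map is bounded in $C([0,T];\cH)$. On such sets it is Lipschitz from $\cH\times\mathsf C_T$ to $C([0,T];\cH)$, and from $\cW\times\mathsf C_T$ to $C([0,T];\cW)$. In particular, $P_t$ is Feller.
\end{lemma}

\begin{proof}
The cubic term is locally Lipschitz from $H^1$ to $L^2$, which gives local well-posedness. The energy identity is
\[
\frac{\dd}{\dd t}E(u,\bar v)=\ip{\nabla u}{\nabla B\omega}+\ip{u^3}{B\omega}-\ip{D(\bar v+B\omega)}{\bar v}.
\]
Its right side is at most $C(y^4+|\omega|y^3)$ in absolute value. This gives \eqref{eq:ybound} and global existence. The Lipschitz bounds follow from Gronwall's inequality and \eqref{eq:potential} with $\cU=u^2+u\tilde u+\tilde u^2$.
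\end{proof}

For Brownian paths, It\^o's formula gives
\begin{equation}\label{eq:ito}
\dd E(X_t)=(\varepsilon-\cD(X_t))\,\dd t+\dd\cM_t,\qquad\dd\cM=\ip v{B\,\dd W},\qquad\dd\langle\cM\rangle\le4\varepsilon E\,\dd t .
\end{equation}
Drop $\cD\ge0$ and apply the Burkholder--Davis--Gundy and Young inequalities, after localization. We get
\begin{equation}\label{eq:moments}
\EE\sup_{t\le T}E(X_t)^p\le C_{p,\varepsilon}(E(\sx)+T)^p,\qquad p,T\ge1 .
\end{equation}

We use the following Strichartz estimate. If $2<q<\infty$, $1/q+3/r=1/2$ and $I=[t_0,t_1]$ has length at most one, then
\begin{equation}\label{eq:strichartz}
\norm z_{L^q(I;L^r)}\le C_q\bigl(\norm{(z,\dot z)(t_0)}_\cH+\norm{\ddot z-\Delta z}_{L^1(I;L^2)}\bigr).
\end{equation}
On $\R^3$ this is classical \cite{GV,KT}. It passes to $\T^3$ by finite speed of propagation.

\begin{lemma}\label{lem:str}
Let $0<\sigma<1$ and $r=6/(1-\sigma)$. For an interval $J$ of length at most one, put $\Lambda=1+\sup_JE(X_t)+(\osc_J\omega)^2$. Then
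\[
\int_J\norm{u_t}_r^2\,\dd t\le C\Lambda^{1+\sigma},
\]
where $C$ depends only on $\sigma$, $B$ and $\norm D_{\mathcal L(L^2)}$.
\end{lemma}

\begin{proof}
Divide $J$ into $n=\lceil\Lambda\rceil$ equal intervals. On one of them, $I=[t_0,t_1]$, let $\zeta(t)=\int_{t_0}^tB(\omega(s)-\omega(t_0))\,\dd s$ and $z=u-\zeta$. Then $\ddot z-\Delta z=\Delta\zeta-u^3-Dv$, whose $L^2$ norm is at most $C\Lambda^{3/2}$. So \eqref{eq:strichartz} with $q=2/\sigma$ gives $\norm u_{L^q(I;L^r)}\le C\Lambda^{1/2}$. By H\"older's inequality, $\int_I\norm u_r^2\le Cn^{\sigma-1}\Lambda$. Sum over the $n$ intervals.
\end{proof}

\section{A probabilistic lemma}

The following is a variant of the Brownian separation lemma of \cite[Appendix B]{LL} at the endpoint exponent $1/2$.

\begin{lemma}\label{lem:sep}
There is a set $\Omega_*\subset\mathsf C_T$ of full Wiener measure with the following property. If $\omega\in\Omega_*$, $c_0,\dots,c_m\in c^{1/2}$, and $c_0+\sum_{j=1}^mc_j\omega^j\equiv0$, then $c_1=\dots=c_m=0$.
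\end{lemma}

\begin{proof}
Let $t_i=iT2^{-n}$ and $\Delta_i\omega=\omega(t_{i+1})-\omega(t_i)$. By L\'evy's theorem on quadratic variation, almost surely
\[
\sum_{t_i<t}\Delta_i\omega^j\,\Delta_i\omega^k\to\delta_{jk}t
\]
for all $j,k$ and all dyadic multiples $t$ of $T$. Let $\Omega_*$ be this event. For $\omega\in\Omega_*$ and any continuous $c:[0,T]\to\R^m$, approximation by step functions gives $\sum_i(c(t_i)\cdot\Delta_i\omega)^2\to\int_0^T|c|^2$. For $c=(c_1,\dots,c_m)$ the hypothesis gives
\[
c(t_i)\cdot\Delta_i\omega=-\Delta_ic_0-\Delta_ic\cdot\omega(t_{i+1})=o(2^{-n/2})
\]
uniformly in $i$. Hence $\int_0^T|c|^2=0$.
\end{proof}

\end{document}
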